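\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ol}{\overline}

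\begin{document}
\title[Stability of the exterior cube $\gamma$-factors: a short proof]
{A short proof of the stability of the exterior cube $\gamma$-factors for $\mathrm{GL}(6)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short local proof of a theorem of Deng and She: for an irreducible generic representation $\pi$ of $\GL_6$ over a $p$-adic field and a sufficiently ramified character $\chi$, the Langlands--Shahidi factor $\gamma(s,\pi\otimes\chi,\wedge^3,\psi)$ depends on $\pi$ only through its central character. We evaluate the equation defining the local coefficient on a single section, which transforms by a character of a congruence subgroup. A trace argument shows that the intertwining operator concentrates this section near one point of the flag variety, and near that point only the central character contributes. The argument uses no orbit spaces, no asymptotics of Bessel functions and no reduction to supercuspidal representations. It also proves the stability of local coefficients for every self-associate maximal parabolic subgroup of a split adjoint group.
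\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $F$ is a finite extension of $\mathbb{Q}_p$, with $p$ arbitrary, and $\psi$ is a non-trivial character of its additive group. Local factors are called stable if a sufficiently ramified twist erases everything about a representation except its central character. Deligne \cite{Del73} proved such a statement for Weil groups, with the determinant in place of the central character. Jacquet and Shalika \cite{JS85} proved it for the Rankin--Selberg factors of general linear groups.

For Langlands--Shahidi factors over $F$, the established approach starts from Shahidi's integral formula for the local coefficient \cite{Sha02} and analyzes the partial Bessel functions which occur in it; see \cite{CPSS08,CST17,SS19,DS25}. In positive characteristic there is a global approach, due to Gan and Lomel\'{\i} \cite{GL18}. Deng and She \cite[Theorem 1.1]{DS26} recently carried out the Bessel function approach for the exterior cube of $\GL_6$, with the following result.

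\begin{thm}\label{main}
Suppose that two irreducible admissible generic representations $\pi_1,\pi_2$ of $\GL_6(F)$ have equal central characters. If the conductor of a character $\chi$ of $F^\times$ is large enough, then
\[
\gamma(s,\pi_1\otimes(\chi\circ\det),\wedge^3,\psi)=\gamma(s,\pi_2\otimes(\chi\circ\det),\wedge^3,\psi).
\]
\end{thm}

Their proof is the only earlier one known to us. After a reduction to supercuspidal representations, it describes an orbit space inside $E_6$ by invariant theory and computes the measure on it. It then uses an explicit Bruhat decomposition, found by computer, and an asymptotic expansion of partial Bessel integrals along the Bruhat cells of a Levi subgroup.

Our aim is a proof which needs none of these steps, nor the formula of \cite{Sha02}. Apart from the definition of the $\gamma$-factor and standard structure theory, we quote only two classical facts of Kostant about Lie algebras, stated in Section \ref{sec:kostant}. Since no computation in $E_6$ is involved, we formulate the result on local coefficients with only the hypotheses that are used.

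\begin{thm}\label{coeff}
Let $G$ be a split semisimple group over $F$ for which the half sum $\rho^\vee$ of the positive coroots is a cocharacter. Let $P=MN$ be a self-associate maximal standard parabolic subgroup, and let $\kappa$ be a non-trivial rational character of $M$. Suppose that two irreducible admissible $\psi$-generic representations $\sigma_1,\sigma_2$ of $M(F)$ have equal central characters. Then
\[
C_\psi(s,\sigma_1\otimes(\chi\circ\kappa))=C_\psi(s,\sigma_2\otimes(\chi\circ\kappa))
\]
for all characters $\chi$ of $F^\times$ of large enough conductor.
\end{thm}

Here is the idea. Let $K_m$ be the principal congruence subgroup of $G$ whose level is half the conductor of $\chi$. After rescaling $\psi$, the twisting character and the Whittaker character combine to a single character $\theta$ of $K_m$. It is represented by an element $\Xi$ of the Lie algebra which \emph{does not depend on $\chi$}. We compute the local coefficient on a $\theta$-eigenvector with small support. Its image under the intertwining operator is again a $\theta$-eigenvector, and this forces the support of the image to satisfy congruences involving $\Xi$. The corresponding equations have exactly one solution in $P\backslash G$ (Proposition \ref{point}). By compactness, the support shrinks to that point as $m$ grows (Proposition \ref{support}). Finally, the Bruhat decomposition of the point has its torus part in the center of $M$. Near it, the Whittaker functions that occur are therefore determined by the central character (Lemma \ref{howe}).

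Several ingredients come from earlier work. The passage from $\GL_6$ to $E_6$ is that of \cite{Kim05,DS26}. The vectors of Lemma \ref{howe} are Howe vectors, which go back to Howe and to Rodier \cite{Rod75}. Baruch \cite{Bar97} applied them to the stability of Rankin--Selberg factors; see also \cite{Zha15}. Rallis and Soudry \cite{RS05} proved stability in the doubling method by applying an intertwining operator to a section with small support. Local coefficients have been computed on vectors with a prescribed type by Jo and Krishnamurthy \cite{JK21}, following Krishnamurthy and Kutzko. The congruences on the support come from the usual intertwining argument of Howe's Kirillov theory \cite{How77}, and regarding a vector as localized at a point of the dual Lie algebra is the viewpoint of Nelson and Venkatesh \cite{NV21}. What we add is the choice of $\Xi$ and the localization at one point, which together take the place of the analysis over Bruhat cells.

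Section 2 fixes the notation and states the facts that we quote. Section 3 recalls the definition of the exterior cube factor, constructs the distinguished point and the test sections, and ends with the proofs of the two theorems.

\section{Notations and preliminaries}
\subsection{Notations}
Let $G$, $P$ and $\kappa$ be as in Theorem \ref{coeff}. We do not distinguish in notation between an algebraic group and its $F$-points.
\begin{itemize}
\item $\cO$ is the ring of integers of $F$ and $\fp$ is its maximal ideal. For $c\in F^\times$ put $\psi_c(b)=\psi(cb)$. The conductor of a ramified character $\chi$ is the least $a$ such that $\chi$ is trivial on $1+\fp^a$.

\item We view $G$ as a Chevalley group over $\cO$, with Borel subgroup $B=TU$, simple roots $\Delta$, root homomorphisms $x_\beta$ and root vectors $X_\beta=dx_\beta(1)$. The character $\psi_c$ of $U$ is given by $x_\alpha(b)\mapsto\psi_c(b)$ for $\alpha\in\Delta$, and is trivial on the other positive root groups. With $t_c=\rho^\vee(c)\in T$ we have $\psi_c(u)=\psi(t_cut_c^{-1})$.

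\item A bar denotes the opposite subgroup or subalgebra. We write $\Delta_M$ for the simple roots of $M$, $Z_M$ for its full center, $U_M=U\cap M$, and $\delta$ for the modulus character of $P$. The Lie algebras of $G,B,T,M,N,Z_M$ are $\fg,\fb,\ft,\fm,\fn,\fz$, and $\fm_D=[\fm,\fm]$. Note that $\dim\fz=1$.

\item $\widetilde\alpha$ is the fundamental weight attached to $P$. Inverting both $\kappa$ and $\chi$ if necessary, we assume that $\kappa$ is a positive multiple of $\widetilde\alpha$.

\item $w\in G$ is the standard representative, relative to the $x_\alpha$, of $w_Gw_M^{-1}$, where $w_G,w_M$ are the longest Weyl group elements. It satisfies $wx_\alpha(b)w^{-1}=x_{w\alpha}(b)$ for $\alpha\in\Delta_M$. That $P$ is self-associate means that $w\Delta_M=\Delta_M$. Hence $w$ normalizes $M$ and $U_M$, preserves $\psi|_{U_M}$, interchanges $N$ and $\ol N$, acts by $-1$ on $\fz$, and inverts $\kappa$ and $\delta$.

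\item $K=G(\cO)$, so that $G=PK$. For $m\ge1$, $K_m$ is the kernel of $K\to G(\cO/\fp^m)$, and $Q_m=Q\cap K_m$ for a subgroup $Q$ of $G$. We have the Iwahori factorizations
\begin{equation}\label{iwahori}
K_m=\ol N_mM_mN_m,\qquad M_m=U_{M,m}T_m\ol U_{M,m}.
\end{equation}
We also use the canonical isomorphism of groups
\[
L:K_m/K_{2m}\longrightarrow \fp^m\fg(\cO)/\fp^{2m}\fg(\cO),
\]
which in matrices is $k\mapsto k-1$. It commutes with conjugation by $K$. For $b\in\fp^m$ it sends $x_\beta(b)$ to $bX_\beta$, and $\mu(1+b)$ to $b\,d\mu(1)$ for every cocharacter $\mu$ of $T$.
\end{itemize}

\subsection{Intertwining operators and local coefficients}
We recall the definition of the local coefficient from \cite[Chapters 3--5]{Sha10}. Let $\sigma$ be an irreducible admissible representation of $M$ with a non-zero $\psi$-Whittaker functional $\lambda$. Put $\sigma_s=\sigma\otimes|\widetilde\alpha|^s$ and $\tau=w(\sigma_s)$, that is, $\tau(h)=\sigma_s(w^{-1}hw)$. Then $\lambda$ is also a $\psi$-Whittaker functional of $\tau$.

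We replace a section $f$ of the normalized induction $\Ind_P^G\sigma_s$ by $\phi(g)=f(w^{-1}g)$. This identifies $\Ind_P^G\sigma_s$ with $\Ind_{\ol P}^G\tau$, the space of smooth functions satisfying
\[
\phi(h\ol ng)=\delta(h)^{-1/2}\tau(h)\phi(g)\qquad(h\in M,\ \ol n\in\ol N).
\]
The standard intertwining operator, which converges for $\mathrm{Re}(s)\gg0$, becomes
\[
J:\Ind_{\ol P}^G\tau\longrightarrow\Ind_P^G\tau,\qquad J\phi(g)=\int_N\phi(ng)\,dn .
\]
The local coefficient is the meromorphic function of $s$ such that, for all $\phi$,
\begin{equation}\label{defC}
\int_N\lambda(\phi(y))\psi^{-1}(y)\,dy=C_\psi(s,\sigma)\int_N\lambda(J\phi(w^{-1}y))\psi^{-1}(y)\,dy .
\end{equation}
Each integral in \eqref{defC} means the common value of the integrals over all sufficiently large compact open subgroups of $N$. The Haar measure on $N$ is fixed once and for all, as in \cite{Sha10}.

Rescaling $\psi$ in \eqref{defC} only introduces a value of the central character $\omega_\tau$.

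\begin{lem}\label{rescale}
Let $c\in F^\times$ and $\lambda'=\lambda\circ\tau(t_c)$. The element $z_c=w^{-1}t_cwt_c^{-1}$ lies in $Z_M$, and for all $\phi$,
\[
\int_N\lambda'(\phi(y))\psi_c^{-1}(y)\,dy=\omega_\tau(z_c)\,C_\psi(s,\sigma)\int_N\lambda'(J\phi(w^{-1}y))\psi_c^{-1}(y)\,dy .
\]
\end{lem}

\begin{proof}
Every root in $\Delta_M$ takes the value $c$ on both $t_c$ and $w^{-1}t_cw$, so $z_c\in Z_M$. Apply \eqref{defC} to the right translate of $\phi$ by $t_c$, and substitute $t_cyt_c^{-1}$ for $y$ on both sides. The two Jacobians cancel, and
\[
\phi(t_cy)=\delta(t_c)^{-1/2}\tau(t_c)\phi(y),\qquad
J\phi(w^{-1}t_cy)=\delta(t_c)^{-1/2}\omega_\tau(z_c)\tau(t_c)J\phi(w^{-1}y).\qedhere
\]
\end{proof}

\subsection{Regular nilpotent elements}\label{sec:kostant}
Let $(\cdot,\cdot)$ be the Killing form of $\fg$. For $\alpha\in\Delta$ let $e_{-\alpha}$ be the vector of weight $-\alpha$ with $(e_{-\alpha},X_\alpha)=1$, and put
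\[
e=\sum_{\alpha\in\Delta}e_{-\alpha},\qquad e_M=\sum_{\alpha\in\Delta_M}e_{-\alpha}.
\]
Since $\Ad(w)$ permutes the $X_\alpha$ with $\alpha\in\Delta_M$, it fixes $e_M$. We use the following two facts.
\begin{enumerate}
\item[(K1)] Two elements of $e+\fb$ which are conjugate under $G$ are conjugate under $U$.
\item[(K2)] The centralizer of $e_M$ in $M$ is contained in $Z_M\ol U_M$.
\end{enumerate}
Over an algebraic closure of $F$, the group $U$ acts freely on $e+\fb$ and its orbits are separated by the $G$-invariant polynomials (\cite[Theorem 7]{Kos63}, \cite[Theorem 1.2]{Kos78}). The conjugating element in (K1) is therefore unique, hence $F$-rational. For (K2), the regular nilpotent element $e_M$ lies in only one Borel subalgebra of $\fm$ \cite[\S5]{Kos59}. So its centralizer lies in $T\ol U_M$, and if $t\ol u$ fixes $e_M$, then $\alpha(t)=1$ for all $\alpha\in\Delta_M$.

\section{Stability of the exterior cube $\gamma$-factors}
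\subsection{The $(G,M)$-pair of type $E_6$}\label{sec:E6}
In this subsection $G$ is split and simply connected of type $E_6$, and $\Delta_M=\Delta\setminus\{\alpha_2\}$ in Bourbaki's numbering. The hypotheses of Theorem \ref{coeff} hold, because the diagram automorphism $-w_G$ fixes $\alpha_2$ and
\[
\rho^\vee=8\alpha_1^\vee+11\alpha_2^\vee+15\alpha_3^\vee+21\alpha_4^\vee+15\alpha_5^\vee+8\alpha_6^\vee .
\]
As an algebraic group $M\simeq(\GL_1\times\SL_6)/\{\pm1\}$, and $(t,x)\mapsto tx$ defines a homomorphism $\iota:M\to\GL_6$. We take $\kappa=\det\circ\,\iota$.

Let $\pi$ be an irreducible admissible generic representation of $\GL_6(F)$. The group $\iota(M(F))$ contains $F^\times\SL_6(F)$, so it is open, normal and of finite index in $\GL_6(F)$. Hence $\pi\circ\iota$ is a finite direct sum of irreducible representations. By uniqueness of Whittaker functionals, exactly one summand $\sigma(\pi)$ is $\psi$-generic. Its central character is $\omega_\pi\circ\iota|_{Z_M}$, and
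\begin{equation}\label{twist}
\sigma(\pi\otimes(\chi\circ\det))=\sigma(\pi)\otimes(\chi\circ\kappa).
\end{equation}
The Langlands--Shahidi exterior cube factor is defined by
\begin{equation}\label{defgamma}
C_\psi(s,\sigma(\pi))=\gamma(s,\pi^\vee,\wedge^3,\psi^{-1})\,\gamma(2s,\omega_\pi^{-1},\psi^{-1}),
\end{equation}
where the last factor is Tate's. See \cite[Theorem 3.5]{Sha90}, \cite[Theorem 8.3.2]{Sha10} and \cite[\S2.5.3]{Kim05}; the normalization is the same as in \cite{DS26}.

Nothing more about $E_6$ is needed, and we return to the setting of Theorem \ref{coeff}.

\subsection{The Bruhat decomposition of one point}
Define $H\in\ft$ by $(H,X)=d\kappa(X)$ for all $X\in\ft$. Then $H$ spans $\fz$. The eigenvalues of $\ad H$ are rational numbers, positive on $\fn$, zero on $\fm$ and negative on $\ol\fn$. Put
\[
\Xi=H+e .
\]

\begin{prop}\label{point}
There is an element $y_0\in N$ with the following properties.
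\begin{enumerate}[\upshape(a)]
\item $w^{-1}y_0\in UZ_M\ol U$.
\item If $g\in G$ and $\Ad(g)\Xi\in H+\fm_D+\fn$, then $g\in Pw^{-1}y_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Xi_M=H+e_M$ and $\Xi'=-H+e$. The semisimple and nilpotent parts of $\Xi_M$ are $H$ and $e_M$. Thus $\ad\Xi_M$ is invertible on each eigenspace of $\ad H$ in $\fn$ and in $\ol\fn$. Conjugating away one graded component at a time gives
\[
\Xi_M+\fn=\Ad(N)\Xi_M,\qquad \Xi_M+\ol\fn=\Ad(\ol N)\Xi_M .
\]
Now $\Xi\in\Xi_M+\ol\fn$ and $\Ad(w^{-1})\Xi'\in\Xi_M+\fn$. So there are $\ol n\in\ol N$ and $n\in N$ with
\[
\Xi=\Ad(\ol n)\Xi_M,\qquad \Xi'=\Ad(wn)\Xi_M .
\]
In particular $\Xi$ and $\Xi'$ are conjugate, and (K1) provides $u\in U$ with $\Xi'=\Ad(u)\Xi$.

The element $n^{-1}w^{-1}u\ol n$ fixes $\Xi_M$, hence fixes both $H$ and $e_M$. The centralizer of $H$ is $M$, so by (K2) this element lies in $Z_M\ol U_M$. Therefore $w^{-1}u\in NZ_M\ol U$. Write $u=u_My_0$ with $u_M\in U_M$ and $y_0\in N$. Then $w^{-1}y_0\in U_Mw^{-1}u$, which proves (a).

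The element $w^{-1}u\in Pw^{-1}y_0$ satisfies the hypothesis of (b), since $\Ad(w^{-1}u)\Xi\in\Xi_M+\fn$. It remains to show that this hypothesis determines the coset $Pg$. As $P$ is the stabilizer of $\fn$, it is enough to determine the subspace $V=\Ad(g^{-1})\fn$.

The derived algebra $\fm_D+\fn$ of $\fm+\fn$ acts on $\fn$ with trace zero. So the hypothesis implies that $V$ is stable under $\ad\Xi$ and that
\[
\tr(\ad\Xi\,|\,V)=\tr(\ad H\,|\,\fn).
\]
Since $\Xi$ is conjugate to $\Xi_M$, the eigenvalues of $\ad\Xi$ on $\fg$, with multiplicity, are those of $\ad H$. Exactly $\dim\fn$ of these rational numbers are positive, and their sum is $\tr(\ad H\,|\,\fn)$. Any other selection of $\dim\fn$ eigenvalues has a strictly smaller sum in $\mathbb{Q}\subset F$. Hence $V$ is the sum of the generalized eigenspaces of $\ad\Xi$ with positive eigenvalue, which does not depend on $g$.
\end{proof}

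\subsection{Howe vectors}\label{sec:howe}
Let $\sigma_1,\sigma_2$ be as in Theorem \ref{coeff}, with non-zero Whittaker functionals $\lambda_1,\lambda_2$.

\subsubsection{Choices independent of $\chi$}
Choose vectors $v_i^0$ with $\lambda_i(v_i^0)=1$, and $\ell\ge1$ such that $M_\ell$ fixes $v_i^0$ in the representation $w(\sigma_i)$ for $i=1,2$. The common central character of the $w(\sigma_i)$ is then trivial on $Z_M\cap K_\ell$, and the Whittaker functions $W_i(h)=\lambda_i(w(\sigma_i)(h)v_i^0)$ satisfy
\begin{equation}\label{agree}
W_1=W_2\quad\text{on } U_MZ_MM_\ell .
\end{equation}

The set $UZ_MT_\ell\ol U$ is open in $G$. By Proposition \ref{point}(a) we can fix $r\ge\ell$ with
\[
w^{-1}y_0K_r\subset UZ_MT_\ell\ol U=N\,(U_MZ_MT_\ell\ol U_M)\,\ol N .
\]
Recall that multiplication $N\times M\times\ol N\to G$ is an open embedding. Let $\cC$ be the set of $M$-components of the elements of $w^{-1}y_0K_r$. It is a compact subset of $U_MZ_MT_\ell\ol U_M$. Since $M$ normalizes $\ol N$, we have $\cC M_r=\cC$.

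\subsubsection{The character $\theta$}
Let $\chi$ have conductor $a\ge2$, and put $m=\lceil a/2\rceil$. As $2m\ge a$, the map $b\mapsto\chi(1+b)$ is an additive character of $\fp^m$. Choose $c\in F^\times$ with
\[
\chi(1+b)^{-1}=\psi_c(b)\qquad(b\in\fp^m).
\]
Since $m\le a-1$, the character $\psi_c$ is trivial on $\fp^a$ but not on $\fp^{a-1}$. In particular $|c|\to\infty$ as $a\to\infty$.

Conjugation by $t_c$ preserves $U_M$, fixes $T$, and multiplies the coordinate of each negative root by a negative power of $c$. For large $|c|$ it therefore moves the $\ol U_M$-components of $\cC$, which form a compact set, into $M_\ell$. From now on we take $a$ so large that
\begin{equation}\label{large}
m\ge r,\qquad |c|\ge1,\qquad t_c\,\cC\,t_c^{-1}\subset U_MZ_MM_\ell .
\end{equation}

The linear form $(\Xi,\cdot)$ equals $d\kappa$ on $\ft$, takes the value $1$ on $X_\alpha$ for $\alpha\in\Delta$, and vanishes on all other root vectors. So it is integral on $\fg(\cO)$, and
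\[
\theta(k)=\psi_c\big((\Xi,L(k))\big)\qquad(k\in K_m)
\]
is a well-defined character of $K_m$. Put
\[
\eta=(\chi\circ\kappa)^{-1}|\widetilde\alpha|^{-s},\qquad
\tau_i=w\big((\sigma_i\otimes(\chi\circ\kappa))_s\big)=w(\sigma_i)\otimes\eta,\qquad
\lambda_i'=\lambda_i\circ\tau_i(t_c).
\]
Evaluating $\theta$ on the generators $x_\beta(b)$ and $\mu(1+b)$, with $b\in\fp^m$, we find
\begin{equation}\label{theta}
\theta=\psi_c\ \text{ on }U_m,\qquad \theta=\eta\ \text{ on }T_m,\qquad \theta=1\ \text{ on }\ol U_m .
\end{equation}

\begin{lem}\label{howe}
There are vectors $v_i$ in the space of $\tau_i$, for $i=1,2$, such that
\begin{enumerate}[\upshape(a)]
\item $\tau_i(k)v_i=\theta(k)v_i$ for all $k\in M_m$;
\item $\lambda_i'(v_i)=1$;
\item $\lambda_1'(\tau_1(h)v_1)=\lambda_2'(\tau_2(h)v_2)$ for all $h\in\cC$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v_i'=\tau_i(t_c)^{-1}v_i^0$. If $k\in T_m\ol U_{M,m}$, then $t_ckt_c^{-1}\in M_\ell$, because $m\ge\ell$ and $|c|\ge1$. Hence $\tau_i(k)v_i'=\eta(k)v_i'=\theta(k)v_i'$ for such $k$. Using Haar measures of total mass one, define
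\[
v_i=\int_{M_m}\theta(k)^{-1}\tau_i(k)v_i'\,dk=\int_{U_{M,m}}\psi_c(u)^{-1}\tau_i(u)v_i'\,du ,
\]
where the second equality follows from \eqref{iwahori} and \eqref{theta}. The first expression gives (a). The second gives
\[
\lambda_i'(\tau_i(h)v_i)=\eta(h)\int_{U_{M,m}}\psi_c(u)^{-1}W_i(t_chut_c^{-1})\,du\qquad(h\in M).
\]
For $h=1$ the integrand is $1$, whence (b). For $h\in\cC$ we have $hu\in\cC M_r=\cC$, so (c) follows from \eqref{large} and \eqref{agree}.
\end{proof}

\subsection{The support of the intertwined sections}
Define $\phi_i\in\Ind_{\ol P}^G\tau_i$ to be zero outside $\ol PK_m$, and
\begin{equation}\label{section}
\phi_i(h\ol nk)=\delta(h)^{-1/2}\theta(k)\,\tau_i(h)v_i\qquad(h\in M,\ \ol n\in\ol N,\ k\in K_m).
\end{equation}
This is well defined by Lemma \ref{howe}(a), since $\ol P\cap K_m=M_m\ol N_m$ and $\theta$ is trivial on $\ol N_m$. Take $\mathrm{Re}(s)$ large enough for $J$ to converge. As $J$ commutes with right translations,
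\begin{equation}\label{eigen}
J\phi_i(gk)=\theta(k)J\phi_i(g)\qquad(g\in G,\ k\in K_m).
\end{equation}

\begin{prop}\label{support}
There is an integer $m_0$, independent of $\chi$ and $s$, such that $J\phi_1$ and $J\phi_2$ vanish outside $Pw^{-1}y_0N_r$ whenever $m\ge m_0$.
\end{prop}

\begin{proof}
Fix a non-trivial cocharacter $\mu$ of $Z_M$. Let $\mathcal{B}$ be the basis of $\fz+\fn$ consisting of $d\mu(1)$ and the root vectors $X_\beta\in\fn$. For $j\ge1$ put
\[
\Sigma_j=\{k\in K:\ (\Ad(k)\Xi-H,X)\in\fp^{j-1}\text{ for all }X\in\mathcal{B}\}.
\]
These sets are compact and decrease with $j$. The orthogonal complement of $\fz+\fn$ is $\fm_D+\fn$, so $\bigcap_j\Sigma_j\subset Pw^{-1}y_0$ by Proposition \ref{point}(b). The set $Pw^{-1}y_0N_r$ is open in the big cell $Pw^{-1}N$, hence in $G$. It therefore contains $\Sigma_{m_0}$ for some $m_0$. Since $G=PK$, it now suffices to show that every $k\in K$ with $J\phi_i(k)\ne0$ lies in $\Sigma_m$.

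Let $X\in\mathcal{B}$ and $b\in\fp^m$. Put $g=x_\beta(b)$ if $X=X_\beta$, and $g=\mu(1+b)$ if $X=d\mu(1)$. Then $g\in P\cap K_m$ and $L(g)=bX$. Because $J\phi_i\in\Ind_P^G\tau_i$, we have
\[
J\phi_i(gk)=\psi_c\big(b\,(H,X)\big)J\phi_i(k).
\]
Indeed, in the first case $g\in N$ and $(H,X)=0$. In the second case $g\in Z_M\cap K_\ell$ acts in $\tau_i$ by the scalar $\eta(g)=\theta(g)=\psi_c(b\,(H,X))$. On the other hand, \eqref{eigen} gives
\[
J\phi_i(gk)=\theta(k^{-1}gk)J\phi_i(k)=\psi_c\big(b\,(\Ad(k)\Xi,X)\big)J\phi_i(k).
\]
If $J\phi_i(k)\neq0$, it follows that $\psi_c$ is trivial on $(\Ad(k)\Xi-H,X)\,\fp^m$. Hence $(\Ad(k)\Xi-H,X)\in\fp^{a-m}\subset\fp^{m-1}$, and $k\in\Sigma_m$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{coeff}]
Let the conductor of $\chi$ be so large that \eqref{large} holds and $m\ge m_0$. These conditions do not involve $s$. By meromorphic continuation, we may assume that $\mathrm{Re}(s)$ is large and that $s$ is a pole of neither local coefficient.

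Apply Lemma \ref{rescale} to $\phi_i$. By \eqref{iwahori} we have $N\cap\ol PK_m=N_m$, and $\phi_i(y)=\psi_c(y)v_i$ on this group. So the left side is $\vol(N_m)$, by Lemma \ref{howe}(b). On the right side only $y\in y_0N_r$ contributes, by Proposition \ref{support}. Thus
\begin{equation}\label{final}
\vol(N_m)=\omega_{\tau_i}(z_c)\,C_\psi(s,\sigma_i\otimes(\chi\circ\kappa))\int_{y_0N_r}\lambda_i'\Big(\int_N\phi_i(nw^{-1}y)\,dn\Big)\psi_c^{-1}(y)\,dy .
\end{equation}
The left side is non-zero, and $\omega_{\tau_1}=\omega_{\tau_2}$. It remains to see that the integral does not depend on $i$.

Fix $y\in y_0N_r$ and let $n\in N$. If $nw^{-1}y\notin\ol PK_m$, then both $\phi_i(nw^{-1}y)$ vanish. Otherwise write $nw^{-1}y=h\ol nk$ as in \eqref{section}. Then
\[
n^{-1}h\ol n=w^{-1}yk^{-1}\in w^{-1}y_0K_r .
\]
This confines $n$ to a compact set, so the inner integral in \eqref{final} is a finite sum and commutes with $\lambda_i'$. It also shows that $h\in\cC$. By Lemma \ref{howe}(c), the number
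\[
\lambda_i'(\phi_i(nw^{-1}y))=\delta(h)^{-1/2}\theta(k)\,\lambda_i'(\tau_i(h)v_i)
\]
is therefore the same for $i=1$ and $i=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $G$, $P$ and $\kappa$ as in Section \ref{sec:E6}. The contragredients $\pi_1^\vee,\pi_2^\vee$ are generic and have equal central characters. Apply Theorem \ref{coeff} with the additive character $\psi^{-1}$, the $\psi^{-1}$-generic summands of $\pi_i^\vee\circ\iota$, and the twisting character $\chi^{-1}$. By \eqref{twist} and \eqref{defgamma}, the product
\[
\gamma(s,\pi_i\otimes(\chi\circ\det),\wedge^3,\psi)\,\gamma(2s,\omega_{\pi_i}\chi^6,\psi)
\]
is independent of $i$ once the conductor of $\chi$ is large. The Tate factor is a non-zero meromorphic function which is also independent of $i$, and cancelling it proves the theorem.
\end{proof}

\begin{remark}
The condition on $\rho^\vee$ holds for every split adjoint group. So Theorem \ref{coeff} also covers, for example, the local coefficient in $G_2$ which Shankman and She \cite{SS19} use for the symmetric cube of $\GL_2$.
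\end{remark}

\end{document}
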